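\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ot}{\otimes}
\newcommand{\ep}{\varepsilon}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Tor}{\operatorname{Tor}}

\title{On commutativity of $p$-divisible groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that commutativity can be omitted from the definition of a $p$-divisible group, over an arbitrary base. The main step is to show that the higher torsion subschemes carry no nontrivial grading compatible with the $p$-th power map. We deduce a uniform statement for truncated groups, which is optimal up to an additive constant, and the commutativity of formal group laws of finite height. We also show that $p$-divisible groups have no quantum deformations.
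\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and $R$ a commutative ring. If $E$ is an abelian scheme of relative dimension $g$ over $R$, then the kernels $E[p^n]$ form a chain of finite locally free group schemes of orders $p^{2gn}$, each cut out in the next by the equation $x^{p^n}=1$. Tate \cite{Ta} made these properties the definition of a {\em $p$-divisible group}, with the further requirement that the groups be commutative. For $E$ itself, commutativity is a theorem rather than an axiom \cite[Corollary 6.5]{MFK}.

The equation $x^{p^n}=1$ makes sense in any group scheme, although the power map need not be a homomorphism. So one can delete the word ``commutative'' from Tate's definition and ask whether any new objects appear. We remember this question being attributed to Tate and Serre, but we cannot point to a printed source for the attribution. We know of no solution in the literature.

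Some cases are within reach of classical results, and we claim no novelty for them. For constant groups the question belongs to the theory of \v{C}ernikov groups (see \cite{Ro}). For formal Lie groups over an algebraically closed field it falls under the structure theory of Dieudonn\'e and Manin \cite{Di,Man}. One-dimensional formal group laws are commutative over every ring without nonzero nilpotent torsion elements, by Lazard and Connell \cite{La,Co}. Finally, arguments in the style of Drinfeld's rigidity lemma \cite[\S1.1]{Ka} allow one to pass from a residue field to an Artinian ring.

These methods suggest the answer over a noetherian base, but they do not give it in general. A $p$-divisible group is an infinite tower, which need not descend to a noetherian subring. Moreover, rigidity fails for nil ideals: over $\cO_{\mathbb{C}_p}/p$, a compatible system of primitive roots of unity defines a nonzero homomorphism $\Q_p/\Z_p\to\mu_{p^\infty}$ that vanishes over the residue field. In Subsection \ref{ss:example} we even give a noncommutative formal group law over a local ring whose special fibre is multiplicative.

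We prove that there are no noncommutative $p$-divisible groups over any base (Theorem \ref{thm:tate}). It is not even necessary to assume that the solutions of $x^{p^n}=1$ form subgroups: a $p$-power torsion sheaf of groups is commutative as soon as its $p$-th power map is finite locally free and surjective (Theorem \ref{thm:main}). Because the base is arbitrary, the result has a consequence for finite chains. In a chain of height $h$ and length $N$, the $n$-th group is commutative whenever $N\ge 2n+c$, where $c$ depends only on $p$ and $h$ (Theorem \ref{thm:truncated}). For odd $p$ and $h=3$, Heisenberg groups show that the coefficient $2$ cannot be lowered.

The proof does not use the classical results above. It rests on a comparison of degrees. In characteristic $p$ the power map has zero derivative, so it cannot preserve a nontrivial grading on a large torsion subscheme (Proposition \ref{prop:grading}). This forces the automorphisms of that subscheme which commute with the power map to form a group scheme of finite exponent (Theorem \ref{thm:exponent}). A divisible torsion group can only map trivially to such a group, and this applies to the action by conjugation.

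In Section \ref{s:examples} we apply the main theorem to formal group laws of finite height (Theorem \ref{thm:formal}). We also show, by a separate argument, that deforming a $p$-divisible group as a system of bialgebras destroys neither commutativity nor cocommutativity (Theorem \ref{thm:quantum}).

\section{Preliminaries}

\subsection{Groups and power maps}

Rings and algebras are commutative, except for the bialgebras of Subsection \ref{ss:quantum}. By an {\em $R$-group} we mean a sheaf of groups, not necessarily commutative, on the category of $R$-algebras with the fppf topology. Commutativity is local on the base, so our results over rings extend at once to arbitrary base schemes.

For an $R$-group $G$ we write
\[
f\colon G\to G,\quad f(x)=x^p,\qquad\qquad X_n=\{x\in G\mid x^{p^n}=1\}.
\]
Thus $f$ is a morphism of sheaves of sets and $X_n$ is a subsheaf of sets, with $X_0=\Spec R$ and $f^{-1}(X_n)=X_{n+1}$. In particular, $f$ restricts to an endomorphism of $X_n$. Conjugation commutes with $f$ and preserves each $X_n$. If $z\in G(R)$ is central in $G$, then
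\begin{equation}\label{eq:fibre}
f(zx)=f(z)f(x)\qquad\text{and}\qquad (f^m)^{-1}\big(f^m(z)\big)=zX_m .
\end{equation}

\begin{defn}
An $R$-group $G$ is {\em admissible} if every $X_n$ is a finite locally free $R$-scheme and $G(S)=\bigcup_n X_n(S)$ for every $R$-algebra $S$. An admissible group is {\em divisible} if every $f\colon X_{n+1}\to X_n$ is finite locally free and surjective.
\end{defn}

Both properties are preserved by base change. In an admissible group, $X_n$ is a closed subscheme of $X_{n+1}$. In a divisible group, every point becomes a $p^m$-th power after a faithfully flat extension, for any given $m$. The {\em commutative} divisible admissible groups are exactly the $p$-divisible groups in the usual sense \cite[Chapter I, \S2]{Me}.

If $G$ is admissible over a field $k$, we let $\Lie G$ be the kernel of $G(k[\epsilon])\to G(k)$, where $\epsilon^2=0$. This is the union of the tangent spaces of the $X_n$ at $1$. As for group schemes, the group law of $\Lie G$ is its vector space addition, so $f$ acts on it as multiplication by $p$. Translation embeds the tangent space of $X_n$ at any rational point into $\Lie G$.

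\subsection{Tate systems}

The following is Tate's definition with commutativity left out.

\begin{defn}
A {\em Tate system} of height $h$ and level $N\le\infty$ over $R$ is a chain $1=G_0\subset G_1\subset G_2\subset\cdots$ of finite locally free group schemes, ending with $G_N$ if $N$ is finite, such that $G_n$ has order $p^{nh}$ and, for $n<N$, is the closed subgroup scheme of $G_{n+1}$ defined by $x^{p^n}=1$.
\end{defn}

By induction on $m$, the equation $x^{p^n}=1$ defines $G_n$ in $G_m$ for all $m>n$. Hence $G_n$ is normal in $G_m$. If $N=\infty$, then $G=\bigcup_n G_n$ is an admissible $R$-group with $X_n=G_n$. Divisibility is not part of the definition; it will be proved in Section \ref{s:tate}.

\section{The case of an algebraically closed field}\label{s:field}

In this section $k$ is an algebraically closed field and $G$ is an admissible $k$-group. We set
\[
\Gamma=G(k),\qquad D=\bigcap_{m\ge0}f^m(\Gamma).
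\]
The length of a finite $k$-scheme $Y$ is denoted by $\len Y$.

\begin{lemma}\label{lem:points}
\begin{enumerate}
\item If $\operatorname{char}k\ne p$, then every $X_n$ is \'etale.
\item The set $D$ is a subgroup of $\Gamma$, it is central in $G$, and $f(D)=D$.
\item There exists $m$ such that $f^m(\Gamma)\cap X_1(k)\subset D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every element of the vector space $\Lie G$ is killed by a power of $p$, so $\Lie G=0$. Hence all tangent spaces of $X_n$ vanish.

(2) Fix $n$. The group $\Gamma$ acts on $\cO(X_n)$ by conjugation, through operators of $p$-power order. These orders are bounded: in characteristic $p$ the operators are unipotent, and otherwise they come from permutations of the finite set $X_n(k)$. So $f^m(\Gamma)$ acts trivially on $X_n$ for large $m$. As $n$ is arbitrary, $D$ is central in $G$.

Clearly $f(D)\subset D$. For $d\in D$, the sets $\{x\in f^m(\Gamma)\mid x^p=d\}$ are finite, nonempty and decreasing in $m$. A common element is a $p$-th root of $d$ in $D$. Thus $f(D)=D$. In particular, the elements of $D$ have central $p^m$-th roots for every $m$, so $D$ is closed under products and inverses.

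(3) The subsets $f^m(\Gamma)\cap X_1(k)$ of the finite set $X_1(k)$ decrease with $m$.
\end{proof}

Suppose now that $\operatorname{char}k=p$. Let $O_n$ be the local ring of $X_n$ at $1$. Since $f$ kills $\Lie G$, the surjections $O_{n+1}\to O_n$ induce isomorphisms of cotangent spaces for $n\ge1$. Therefore $B=\varprojlim O_n$ is a complete noetherian local ring. By Chevalley's theorem, the limit topology on $B$ is the adic topology of its maximal ideal $\fm$. So $B$ pro-represents the functor $S\mapsto\ker(G(S)\to G(k))$ on finite local $k$-algebras. The power map corresponds to a local endomorphism $\varphi$ of $B$, and
\begin{equation}\label{eq:contracting}
\varphi(\fm)\subset\fm^2,\qquad O_n=B/\varphi^n(\fm)B .
\end{equation}

The next lemma is an instance of Kunz's regularity criterion \cite{Ku}, in its form for contracting endomorphisms. We include the short argument, which goes back to Herzog \cite{He}.

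\begin{lemma}[cf.\ \cite{AIM}]\label{lem:regular}
If $\operatorname{char}k=p$ and $G$ is divisible, then $B\simeq k[[x_1,\ldots,x_d]]$ for some $d\ge0$.
\end{lemma}

\begin{proof}
The ring $O_{n+1}=B\ot_{\varphi,B}O_n$ is flat over $O_n$ for all $n$. Every $B/\fm^j$ is a quotient of some $O_n$, so $\varphi$ is flat by the local criterion \cite[Theorem 22.3]{Mat}.

Let $\bar B$ be the quotient of $B$ by a maximal regular sequence, of length $r$. Choose $s\ne0$ in the socle of $\bar B$, and $n$ such that $s\notin\fm^{2^n}\bar B$. Let $F$ be a minimal free resolution of $k$ over $B$. Its base change $F'$ along $\varphi^n$ is a free resolution of $O_n$ whose differentials have entries in $\fm^{2^n}$. If $F_{r+1}\ne0$, then $s$ times a basis vector is a cycle in $F'_{r+1}\ot\bar B$ that is not a boundary. This contradicts $\Tor^B_{r+1}(O_n,\bar B)=0$. So $k$ has finite projective dimension, and $B$ is regular.
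\end{proof}

\begin{cor}\label{cor:local}
Suppose that $\operatorname{char}k=p$ and that $G$ is divisible. Let $n\ge1$, and for $g\in X_n(k)$ let $(A_g,\fm_g)$ be the local ring of $X_n$ at $g$. Then:
\begin{enumerate}
\item $A_g/\fm_g^{2^n}\simeq k[x_1,\ldots,x_d]/(x_1,\ldots,x_d)^{2^n}$;
\item $f^*(\fm_{f(g)})\subset\fm_g^2$;
\item the fibre of $f\colon X_n\to X_n$ through $g$ has length at most $\len X_1$.
\end{enumerate}
\end{cor}

\begin{proof}
Since $f$ is surjective on $k$-points, $\Gamma=D$ is central in $G$. By \eqref{eq:fibre}, translation by $g$ reduces (1) and (2) to the case $g=1$, where they follow from \eqref{eq:contracting} and Lemma \ref{lem:regular}. The fibre in (3) is contained in $gX_1$.
\end{proof}

\section{The absence of gradings compatible with the power map}

We keep the notation of Section \ref{s:field}.

\begin{prop}\label{prop:grading}
Suppose that $\operatorname{char}k=p$, that $G$ is divisible, and that $2^n>\len X_1$. Let the algebras $A_g$, $g\in X_n(k)$, be $\Z$-graded so that the ideals $\fm_g$ are homogeneous and the maps $f^*\colon A_{f(g)}\to A_g$ preserve degrees. Then all these gradings are trivial.
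\end{prop}

\begin{proof}
Each $A_g$ is generated by homogeneous lifts of a basis of $\fm_g/\fm_g^2$. So if some grading is nontrivial, then a nonzero degree occurs in one of these cotangent spaces. Let $w$ be the largest degree that occurs in any of them. After reversing all the gradings if necessary, we have $w>0$.

Choose $g$ and homogeneous elements $x_1,\ldots,x_d\in\fm_g$ that lift a basis of $\fm_g/\fm_g^2$, with $\deg x_1=w$. By Corollary \ref{cor:local}(1) and a dimension count, these elements satisfy no relations in $A_g/\fm_g^{2^n}$ other than the vanishing of the monomials of length $2^n$. Hence there is a surjection of graded algebras
\[
\gamma\colon A_g\to k[t]/(t^{2^n}),\qquad \gamma(x_1)=t,\quad \gamma(x_i)=0\ \ (i>1),
\]
where $\deg t=w$.

The ideal $\fm_{f(g)}$ is generated by homogeneous elements $y$ of degree at most $w$. For such $y$, the element $\gamma(f^*y)$ lies in $(t^2)$ by Corollary \ref{cor:local}(2). But the nonzero homogeneous elements of $(t^2)$ have degree at least $2w$, so $\gamma(f^*y)=0$. Thus the closed subscheme of length $2^n$ defined by $\gamma$ lies in a single fibre of $f$. This contradicts Corollary \ref{cor:local}(3).
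\end{proof}

\begin{cor}\label{cor:order}
Let $G$ be a divisible admissible group over an algebraically closed field $k$ of any characteristic, and let $2^n>\len X_1$. Then every automorphism of the $k$-scheme $X_n$ that commutes with $f$ has finite order.
\end{cor}

\begin{proof}
If $\operatorname{char}k\ne p$, this follows from Lemma \ref{lem:points}(1). Let $\operatorname{char}k=p$. Replacing the automorphism $\sigma$ by a power, we may assume that it fixes every point of $X_n(k)$. Then $\sigma^*$ acts on each $A_g$ and preserves $\fm_g$.

Let $\Lambda\subset k^\times$ be the group generated by the eigenvalues of these actions. The generalized eigenspaces define $\Lambda$-gradings of the algebras $A_g$, for which the $\fm_g$ are homogeneous and $f^*$ preserves degrees. If the finitely generated group $\Lambda$ were infinite, a surjection $\Lambda\to\Z$ would turn these into $\Z$-gradings, not all trivial. This is excluded by Proposition \ref{prop:grading}. So $\Lambda$ is finite and a power of $\sigma^*$ is unipotent. In characteristic $p$, a unipotent operator has finite order.
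\end{proof}

We return to an arbitrary ring $R$. For an admissible $R$-group $G$ and an $R$-algebra $S$, let $\cA_n(S)$ be the group of automorphisms of the $S$-scheme $(X_n)_S$ that commute with $f$. The functor $\cA_n$ is a closed subscheme of the general linear group of the finite projective module $\cO(X_n)$, so it is affine.

\begin{thm}\label{thm:exponent}
Let $G$ be a divisible admissible $R$-group. Suppose that $2^n$ exceeds the rank of $X_1$ at every point of $\Spec R$. Then there is an integer $e\ge1$ such that $\sigma^e=1$ for all $R$-algebras $S$ and all $\sigma\in\cA_n(S)$.
\end{thm}

\begin{proof}
It suffices to treat the universal point $\sigma$ over $S=\cO(\cA_n)$. We view it as an automorphism of the $S$-algebra $A=\cO(X_n)\ot_RS$.

For $m\ge1$, let $I_m\subset S$ be the ideal generated by the matrix coefficients of $\sigma^{m!}-1$. These ideals are finitely generated and decrease with $m$. By Corollary \ref{cor:order}, applied over algebraic closures of residue fields, every prime of $S$ contains some $I_m$. Thus the constructible sets $V(I_m)$ form an increasing cover of $\Spec S$. The constructible topology is compact \cite[Tag 0901]{St}, so $V(I_m)=\Spec S$ for some $m$. This ideal $I=I_m$ is nil and finitely generated, hence nilpotent.

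By Lemma \ref{lem:points}(1) and Nakayama's lemma, the finite $R$-module $\Omega_{X_n/R}$ vanishes after inverting $p$. So it is killed by some $p^a$. Let $J\subset S$ be an ideal and $\tau$ an automorphism of the $S$-algebra $A$ with $(\tau-1)A\subset JA$. Then $\tau-1$ induces an $S$-linear derivation $A\to JA/J^2A$, which is killed by $p^a$. Since also $(\tau-1)^2A\subset J^2A$, the binomial formula gives
\[
(\tau^{p^a}-1)A\subset J^2A .
\]
We start with $\tau=\sigma^{m!}$ and apply this successively with $J=I,I^2,I^4,\ldots$. It follows that $\sigma^{m!\,p^{aj}}=1$ as soon as $I^{2^j}=0$.
\end{proof}

\section{A sufficient condition for commutativity}

\begin{thm}\label{thm:main}
Let $R$ be any ring and $G$ a sheaf of groups over $R$ in which every point is killed by a power of $p$. Suppose that the $p$-th power map of $G$ is representable by finite locally free surjective morphisms. Then $G$ is commutative, and hence is a $p$-divisible group.
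\end{thm}

\begin{proof}
The hypotheses say exactly that $G$ is admissible and divisible. The rank of $X_1$ is bounded on $\Spec R$, so Theorem \ref{thm:exponent} applies to all large $n$. Fix such an $n$, and let $p^b$ be the largest power of $p$ dividing the corresponding exponent $e$.

Conjugation defines a homomorphism $\rho\colon G\to\cA_n$. For every point $y$ of $G$, the order of $\rho(y)$ is a power of $p$ and divides $e$, so $\rho(y^{p^b})=1$. Every point of $G$ has the form $y^{p^b}$ after a faithfully flat extension. Therefore $\rho$ is trivial, that is, $G$ centralizes $X_n$. Since $G$ is the union of these $X_n$, it is commutative.
\end{proof}

\section{Tate systems}\label{s:tate}

To apply Theorem \ref{thm:main} to Tate systems we must derive divisibility from the orders of the groups. We use the following consequence of Nakayama's lemma. Let $Y\to Z$ be a morphism of finite schemes over an algebraically closed field whose fibres have length at most $q$, and let $Z'$ be the union of the components of $Z$ that meet the image. Then
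\begin{equation}\label{eq:length}
\len Y\le q\,\len Z' .
\end{equation}
If $\len Y=q\len Z$, then $Y$ is locally free of rank $q$ over $Z$.

\begin{prop}\label{prop:count}
Let $G$ be an admissible $R$-group. If there is an integer $q$ such that $X_n$ has rank $q^n$ for all $n$, then $G$ is divisible.
\end{prop}

\begin{proof}
By the fibrewise criterion for flatness \cite[11.3.10]{EGA}, we may assume that $R=k$ is an algebraically closed field. Let $\Gamma$, $D$ and $m$ be as in Lemma \ref{lem:points}.

Consider $f^m\colon X_{m+1}\to X_1$. The points in its image lie in $D$, so they have central $p^m$-th roots. By \eqref{eq:fibre}, its nonempty fibres are translates of $X_m$ and have length $q^m$. Now \eqref{eq:length} gives $q^{m+1}\le q^m\len Z'$, where $Z'\subset X_1$. As $\len X_1=q$, we get $Z'=X_1$, and hence $X_1(k)\subset D$.

It follows that $\Gamma=D$, by induction on the order of an element. Indeed, if $x\in\Gamma$ has order $p^j>1$, then $x^{p^{j-1}}\in X_1(k)\subset D$, so $x^{p^{j-1}}=z^{p^{j-1}}$ for some $z\in D$. Then $xz^{-1}$ has smaller order, so it lies in $D$, and so does $x$.

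Thus every fibre of $f\colon X_{n+1}\to X_n$ is a translate of $X_1$. Since $\len X_{n+1}=q\len X_n$, this morphism is locally free of rank $q$.
\end{proof}

\begin{thm}\label{thm:tate}
Over any ring, the groups in a Tate system of infinite level are commutative. More generally, an admissible group is commutative if $X_n$ has rank $p^{nh}$ for all $n$.
\end{thm}

\begin{proof}
Combine Proposition \ref{prop:count} and Theorem \ref{thm:main}.
\end{proof}

We turn to finite levels. In the next lemma Theorem \ref{thm:tate} is applied to a ring that is not known to be noetherian.

\begin{lemma}\label{lem:uniform}
Given $p$ and $h$, there is an integer $c\ge4$ such that $G_3$ is commutative in every Tate system of height $h$ and level at least $c$, over any ring.
\end{lemma}

\begin{proof}
By a {\em framing} of a Tate system of finite level $N$ we mean the following data.
\begin{itemize}
\item For each $j\le N$, a basis $e_1,\ldots,e_{p^{jh}}$ of $\cO(G_j)$, such that the restriction $\cO(G_{j+1})\to\cO(G_j)$ sends $e_i$ to $e_i$ if $i\le p^{jh}$ and to $0$ otherwise.
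\item For each $j<N$ and $p^{jh}<i\le p^{(j+1)h}$, elements $a_{il}\in\cO(G_{j+1})$ such that
\[
e_i=\sum_l a_{il}\big((f^j)^*e_l-\ep(e_l)\big)\quad\text{in }\cO(G_{j+1}),
\]
where $\ep$ is the counit.
\end{itemize}
Every Tate system of finite level over a local ring has a framing.

A framed system is described by finitely many structure constants and the coordinates of the $a_{il}$. They are subject to finitely many polynomial equations: the axioms of a commutative Hopf algebra, compatibility with restriction, the displayed relations, and the triviality of $f^j$ on $G_j$ for $j<N$. The last two conditions together say that $G_j$ is defined in $G_{j+1}$ by $x^{p^j}=1$. So framed systems of level $N$ are represented by a ring $U_N$. Forgetting the top level gives homomorphisms $U_N\to U_{N+1}$.

The ring $U=\varinjlim U_N$ carries a Tate system of infinite level, which is commutative by Theorem \ref{thm:tate}. Commutativity of $G_3$ amounts to the vanishing of finitely many elements of $U_3$. They vanish in $U$, hence in $U_c$ for some $c\ge4$. This proves the lemma over local rings, and the general case follows by localization.
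\end{proof}

The passage from $G_3$ to $G_n$ follows the pattern of the theory of uniform pro-$p$ groups \cite{DDMS}.

\begin{thm}\label{thm:truncated}
Let $c=c(p,h)$ be as in Lemma \ref{lem:uniform}. In a Tate system of height $h$ and level $N\ge 2n+c$, over any ring, the group $G_n$ is commutative.
\end{thm}

\begin{proof}
We may assume that $N$ is finite and $n\ge1$. For each $a<N$, the quotients $G_{a+j}/G_a$ form a Tate system of height $h$ and level $N-a$. Put $M=N-c+3$, so that $2n+3\le M<N$. By Lemma \ref{lem:uniform}, the group $G_{a+3}/G_a$ is commutative for $0\le a\le M-3$. We will use that a monomorphism between finite locally free group schemes of the same order is an isomorphism.

\smallskip
{\em Step 1: $K_a=G_{a+2}/G_a$ is central in $G_M/G_a$ for $0\le a\le M-2$.}
For $a\le M-3$, the power map of the commutative group $G_{a+3}/G_a$ induces a monomorphism $K_{a+1}\to K_a$. It is therefore an isomorphism, and it commutes with conjugation by $G_M$. The group $G_M$ acts trivially on its commutative quotient $K_{M-2}$, hence on every $K_a$.

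\smallskip
{\em Step 2: for $j\ge1$ and $a+j+1\le M$, the power map induces an isomorphism of sheaves of sets}
\[
G_{a+j+1}/G_{a+1}\longrightarrow G_{a+j}/G_a .
\]
The map is well defined by Step 1 and \eqref{eq:fibre}. For $j=1$ it is a monomorphism of groups $G_{a+2}/G_{a+1}\to G_{a+1}/G_a$, hence an isomorphism. For $j>1$, Step 1 shows that it is equivariant for the translation actions of these two isomorphic groups. The actions are free, and the induced map of quotients $G_{a+j+1}/G_{a+2}\to G_{a+j}/G_{a+1}$ is an isomorphism by induction on $j$. The claim follows.

\smallskip
Taking $a=0$, we see that $f\colon G_{j+1}\to G_j$ is an epimorphism of sheaves whose fibres are the cosets of the central subgroup $G_1$, for all $j<M$.

\smallskip
{\em Step 3: if $y$ is a point of $G_M$ and $1\le j\le M$, then $y^{p^{j-1}}$ centralizes $G_j$.}
For $j=1$ this follows from Step 1. Suppose that it holds for some $j<M$, and let $\tau$ be conjugation by $y^{p^{j-1}}$. For a point $x$ of $G_{j+1}$ we have $\tau(x)^p=\tau(x^p)=x^p$, so $\tau(x)=xz$ with $z$ in $G_1$. Since $\tau(z)=z$, we get $\tau^p(x)=xz^p=x$.

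\smallskip
By Step 2, every point of $G_n$ is locally of the form $y^{p^{n-1}}$ with $y$ in $G_{2n-1}\subset G_M$. By Step 3, it centralizes $G_n$.
\end{proof}

\section{Examples and applications}\label{s:examples}

\subsection{Heisenberg groups}

Let $p$ be odd. Consider the constant group $(\Z/p^N)^3$ with multiplication
\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+xy').
\]
The $m$-th power of $(x,y,z)$ is $\big(mx,my,mz+\binom m2xy\big)$, and $p^n$ divides $\binom{p^n}2$. So the elements killed by $p^n$ form the subgroup $G_n=(p^{N-n}\Z/p^N\Z)^3$, and we obtain a Tate system of height $3$ and level $N$. The group $G_n$ is commutative if and only if $N\ge2n$. Hence the coefficient $2$ in Theorem \ref{thm:truncated} is optimal. Our proof gives no explicit value for $c$, and we do not know whether $N\ge2n$ always suffices.

\subsection{Formal group laws of finite height}

Let $F$ be a formal group law of dimension $d$ over $R$, not assumed commutative. Write $x=(x_1,\ldots,x_d)$, and let $f=(f_1,\ldots,f_d)$ be the power series that describe the $p$-th power map. Over a field of characteristic $p$, we say that $F$ has {\em finite height} if the ideal $(f)$ contains a power of $(x)$.

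\begin{thm}\label{thm:formal}
The law $F$ is commutative in each of the following cases:
\begin{enumerate}
\item $p$ is nilpotent in $R$ and the ideal $(f)\subset R[[x]]$ contains a power of $(x)$;
\item $R$ is a noetherian local ring of residue characteristic $p$, and the special fibre of $F$ has finite height.
\end{enumerate}
\end{thm}

\begin{proof}
In case (2), condition (1) holds modulo every power of the maximal ideal. By Krull's intersection theorem it suffices to treat (1).

Let $G(S)$ be the set of $d$-tuples of nilpotent elements of $S$, with the group law $F$. If the coordinates of a point generate the ideal $I$, then those of its $p$-th power lie in $(pS+I)I$. So every point is killed by a power of $p$.

Let $a\in G(S)$. The ideal $\fb=(f_1-a_1,\ldots,f_d-a_d)$ of $S[[x]]$ contains some $(x)^M$. So the fibre of the power map over $a$ is the spectrum of the finite $S$-algebra $S[[x]]/\fb$. It maps onto $\Spec S$, because the $a_i$ are nilpotent.

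It remains to see that this algebra is locally free. Choose polynomials $\tilde f_i\equiv f_i \pmod{(x)^{M+1}}$. By Nakayama's lemma, the $\tilde f_i-a_i$ also generate $\fb$. Put $C=S[x]/(\tilde f_1-a_1,\ldots,\tilde f_d-a_d)$ and $\fa=(x)C$. Then $C/\fa^j=S[[x]]/\fb$ for all $j\ge M$. So the finitely generated ideal $\fa^M$ equals its square, and $S[[x]]/\fb$ is obtained from $C$ by inverting an idempotent. It therefore has a presentation with $d+1$ generators and $d+1$ relations, and its fibres over $S$ have dimension zero. Such an algebra is flat \cite[Tag 00SW]{St}, and being finite and finitely presented it is locally free. Now Theorem \ref{thm:main} applies.
\end{proof}

\subsection{A noncommutative law with multiplicative special fibre}\label{ss:example}

The noetherian hypothesis in Theorem \ref{thm:formal}(2) cannot be removed. Let $R=\Z_p\oplus I$, where $I=\Q_p/\Z_p$ and $I^2=0$. This is a local ring with residue field $\mathbb{F}_p$. Put $u_i=1+x_i$ and $v_i=1+y_i$ for $i=1,2$, and let $\kappa(u,v)\in I[[x,y]]$ be the class of $\log(u_1)\log(v_2)$. The series $\kappa$ is additive in each argument with respect to coordinatewise multiplication. It is unchanged when its arguments are altered by series with coefficients in $I$. Hence
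\[
u*v=\big(u_1v_1(1+\kappa(u,v)),\ u_2v_2\big)
\]
is a formal group law over $R$, with special fibre $\widehat{\mathbb{G}}_m^2$. It is not commutative, since the coefficient of $x_1^py_2$ in $\kappa(u,v)-\kappa(v,u)$ is $\pm1/p\ne0$.

\subsection{Deformations as bialgebras}\label{ss:quantum}

We now allow the algebras of functions to be noncommutative as well. The proof below uses the Poisson bracket on the classical limit of a Hopf algebra \cite{Dr}.

\begin{thm}\label{thm:quantum}
Let $(R,\fm)$ be a noetherian local ring with residue field $k$ of characteristic $p$. Let $\cdots\to H_2\to H_1$ be surjective homomorphisms of $R$-bialgebras that are finite free as modules. Suppose that their reduction modulo $\fm$ is the system $\cO(G_n)$ of a $p$-divisible group over $k$. Then every $H_n$ is commutative and cocommutative.
\end{thm}

\begin{proof}
By Krull's theorem and induction, we may assume that $\fm I=0$ for an ideal $I\subset\fm$ such that all the $H_n/IH_n$ are commutative and cocommutative. Fix a linear form $\lambda\colon I\to k$.

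Let $H$ be one of the $H_n$ or one of their duals. Put $\bar H=H/\fm H$, which is a commutative and cocommutative Hopf algebra, and let $\cS$ be its antipode. The commutator of $H$ induces a bilinear map $\bar H\times\bar H\to IH=I\ot_k\bar H$. Composing with $\lambda$, we obtain a biderivation $\{\,,\}$ of $\bar H$. Since the coproduct of $H$ is multiplicative, we have, in Sweedler notation,
\[
\Delta\{a,b\}=\{a_{(1)},b_{(1)}\}\ot a_{(2)}b_{(2)}+a_{(1)}b_{(1)}\ot\{a_{(2)},b_{(2)}\}.
\]
Define $\beta(a,b)=\{a_{(1)},b_{(1)}\}\,\cS(a_{(2)}b_{(2)})$. The last formula and the Leibniz rule give
\begin{align}
\Delta\beta(a,b)&=\beta(a,b)\ot1+1\ot\beta(a,b),\label{eq:primitive}\\
\beta(aa',b)&=\ep(a)\beta(a',b)+\ep(a')\beta(a,b).\label{eq:derivation}
\end{align}
The map $\beta$ is compatible with homomorphisms of bialgebras, and $\{a,b\}=\beta(a_{(1)},b_{(1)})a_{(2)}b_{(2)}$. So $H$ is commutative provided that $\beta=0$ for every $\lambda$.

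By \eqref{eq:primitive}, the values of $\beta$ on $\bar H_{n+1}$ are homomorphisms $G_{n+1}\to\mathbb{G}_a$. They vanish on $G_n=pG_{n+1}$. As $\bar H_{n+1}\to\bar H_n$ is surjective, $\beta=0$ on $\bar H_n$. Thus $H_n$ is commutative.

The inclusion $\bar H_n^*\subset\bar H_{n+1}^*$ corresponds to the map of Cartier duals $G_{n+1}^\vee\to G_n^\vee$ given by multiplication by $p$, whose derivative is zero. So the augmentation ideal of $\bar H_n^*$ lies in the square of that of $\bar H_{n+1}^*$. By \eqref{eq:derivation}, $\beta$ vanishes on $\bar H_n^*$. Thus $H_n^*$ is commutative, that is, $H_n$ is cocommutative.
\end{proof}

\begin{thebibliography}{DDMS}

\bibitem[AIM]{AIM} L.~L. Avramov, S. Iyengar and C. Miller, \emph{Homology over local homomorphisms}, Amer. J. Math. \textbf{128} (2006), 23--90.

\bibitem[Co]{Co} I.~G. Connell, \emph{Abelian formal groups}, Proc. Amer. Math. Soc. \textbf{17} (1966), 958--959.

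\bibitem[Di]{Di} J. Dieudonn\'e, \emph{Introduction to the theory of formal groups}, Marcel Dekker, New York, 1973.

\bibitem[DDMS]{DDMS} J.~D. Dixon, M.~P.~F. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem[Dr]{Dr} V.~G. Drinfeld, \emph{Quantum groups}, Proc. Internat. Congress Math. (Berkeley, 1986), Amer. Math. Soc., 1987, 798--820.

\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

\bibitem[He]{He} J. Herzog, \emph{Ringe der Charakteristik $p$ und Frobeniusfunktoren}, Math. Z. \textbf{140} (1974), 67--78.

\bibitem[Ka]{Ka} N. Katz, \emph{Serre--Tate local moduli}, in: Surfaces alg\'ebriques, Lecture Notes in Math. \textbf{868}, Springer, 1981, 138--202.

\bibitem[Ku]{Ku} E. Kunz, \emph{Characterizations of regular local rings of characteristic $p$}, Amer. J. Math. \textbf{91} (1969), 772--784.

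\bibitem[La]{La} M. Lazard, \emph{La non-existence des groupes de Lie formels non ab\'eliens \`a un param\`etre}, C. R. Acad. Sci. Paris \textbf{239} (1954), 942--945.

\bibitem[Man]{Man} Yu.~I. Manin, \emph{The theory of commutative formal groups over fields of finite characteristic}, Russian Math. Surveys \textbf{18} (1963), no.~6, 1--83.

\bibitem[Mat]{Mat} H. Matsumura, \emph{Commutative ring theory}, Cambridge Univ. Press, 1986.

\bibitem[Me]{Me} W. Messing, \emph{The crystals associated to Barsotti--Tate groups: with applications to abelian schemes}, Lecture Notes in Math. \textbf{264}, Springer, 1972.

\bibitem[MFK]{MFK} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric invariant theory}, 3rd ed., Springer, 1994.

\bibitem[Ro]{Ro} D.~J.~S. Robinson, \emph{Finiteness conditions and generalized soluble groups, Part 1}, Springer, 1972.

\bibitem[St]{St} The Stacks Project Authors, \emph{The Stacks Project}, \texttt{https://stacks.math.columbia.edu}.

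\bibitem[Ta]{Ta} J. Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967, 158--183.

\end{thebibliography}

\end{document}
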